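\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\UW}{\mathrm{UW}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[A sharp waist inequality]
{A sharp waist inequality and the width of submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

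\begin{document}

\begin{abstract}
Let $M$ be a compact submanifold of dimension $k\geq3$ in a Euclidean space
of any dimension. We prove that if $M$ has less volume than a flat $k$-disc
of radius $R$ in every ball of radius $R$, then $M$ can be pushed into a
$(k-1)$-dimensional complex by moving each point at most $R$.
Both constants are optimal. This is the case without parameters of a sharp
waist inequality for piecewise linear maps between arbitrary polyhedra.
For continuous maps we obtain a waist inequality for Hausdorff content with
the optimal exponent and an asymptotically optimal scale factor.
We also show that no such dimension-free inequality holds in general metric
spaces: there are metrics on $\R P^n$ whose Urysohn width tends to infinity
although $e^{o(n)}$ sets of bounded diameter cover the space.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Volume and width}\label{subsec:volume}

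This paper determines the optimal constants in the inequality between width
and volume in Euclidean space, and in its version for the fibers of a map.
The starting point is the waist inequality that Huo, Ouyang, Shi and
Tsukamoto \cite{HOST} found in their work on mean dimension.
The case of a single submanifold is the easiest to state, so it comes first.
Fibers are treated in \S\ref{subsec:waist}, and general metric spaces in
\S\ref{subsec:general}.

We write $|\cdot|$ for the Euclidean norm, $B(u,R)$ for a closed ball,
$\Hm^k$ for the $k$-dimensional Hausdorff measure, and $\omega_k$ for the
volume of the unit ball $B^k\subset\R^k$.
Let $P$ be a compact metrizable space and $\Phi\colon P\to\R^n$ a continuous
map. Its \textbf{$d$-radius}, or Alexandrov width, is
\[
\Rad_d(\Phi)=\inf\ \sup_{p\in P}|\Phi(p)-\psi(\varphi(p))|,
\]
where the infimum runs over finite simplicial complexes $K$ with
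$\dim K\leq d$ and continuous maps $\varphi\colon P\to K$ and
$\psi\colon K\to\R^n$. It vanishes when $d\geq n$.
For $M\subset\R^n$ we write $\Rad_d(M)$ for the $d$-radius of the inclusion.
The \textbf{Urysohn width} $\UW_d(X)$ of a compact metric space is the infimum
of all $\varepsilon$ such that $X$ has a continuous map to a finite
complex of dimension at most $d$ with fibers of diameter less than $\varepsilon$.
For the Euclidean distance on $M$ we have
$\Rad_d(M)\leq\UW_d(M)\leq2\Rad_d(M)$.

Gromov \cite[Appendix 1]{Gromov83} asked whether the $(k-1)$-width of a
$k$-dimensional manifold is at most $C(k)\Vol^{1/k}$.
Guth \cite{Guth} proved this in a local form: if all balls of radius $R$ in a
closed Riemannian $k$-manifold have volume less than $(R/C(k))^k$, then
$\UW_{k-1}\leq R$. Papasoglu \cite{Papasoglu} found a short proof, and
Nabutovsky \cite{Nabutovsky} showed that $C(k)$ can be taken linear in $k$.
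Round spheres show that $C(k)$ grows at least like $\sqrt k$, and this is the
expected order. For submanifolds of Euclidean space the optimal constant is
known for the filling radius, a homological lower bound for $\Rad_{k-1}$, by
Bombieri and Simon \cite{BS}. For the width itself, to our knowledge, no
bound better than linear in $k$ was known in arbitrary codimension.

\begin{problem}\label{prob:constants}
What are the optimal constants in the width--volume inequality for
submanifolds of Euclidean space?
\end{problem}

Our first result answers this in every dimension $k\geq3$.

\begin{theorem}\label{thm:volume}
Let $M\subset\R^n$ be a compact smooth submanifold of dimension $k\geq3$,
possibly with boundary, and let $R>0$. If
\[
\Vol(M\cap B(u,R))<\omega_kR^k\qquad\text{for every }u\in\R^n,
\]
then $\Rad_{k-1}(M)<R$. In particular,
\begin{equation}\label{eq:volume}
\Rad_{k-1}(M)\leq\left(\frac{\Vol(M)}{\omega_k}\right)^{1/k}.
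\end{equation}
\end{theorem}

Flat discs give equality in \eqref{eq:volume}. The constant
$\omega_k^{-1/k}$ is asymptotic to $\sqrt{k/(2\pi e)}$.

\subsection{Waist inequality}\label{subsec:waist}

Let $Q$ be a finite simplicial complex, and let $f\colon P\to Q$ and
$\Phi\colon P\to\R^n$ be continuous. Given an integer $d\geq\dim Q$, we
always put
\[
k=d+1-\dim Q.
\]
A waist inequality, a notion going back to Almgren and Gromov
\cite{Gromov03}, says that some fiber is large. If $\Rad_d(\Phi)$ is large,
then some set $\Phi(f^{-1}(y))$ should be as large as a $k$-dimensional disc.

Let $\#(A,r)$ be the least number of open sets of diameter less than $r$ that
cover $A$. When $P$ is a finite complex with $\dim P\leq2d-1$, it is proved
in \cite[Theorem 1.6]{HOST} that
\begin{equation}\label{eq:HOST}
\sup_{y\in Q}\#\bigl(\Phi(f^{-1}(y)),r\bigr)\geq
\frac1{\dim Q+1}\left(\frac{\kappa\,\Rad_d(\Phi)}{r}\right)^s,
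\qquad \kappa=1-\frac{s+2}{k-1},
\end{equation}
for $0<s<k-3$ and $r>0$. This is the geometric input to the Hurewicz-type
theorem for mean dimension in that paper. Its authors point out that the
exponent and the constant are not optimal and that $y$ may depend on $r$.
They also ask whether the bound on $\dim P$ is needed.

The following is our main theorem. It has no assumption on $\dim P$.

\begin{theorem}[Sharp waist inequality]\label{thm:main}
Let $P$ and $Q$ be finite simplicial complexes, let $f\colon P\to Q$ be
simplicial, and let $\Phi\colon P\to\R^n$ be affine on each simplex.
Let $d\geq\max\{2,\dim Q\}$. Then for every $0<R<\Rad_d(\Phi)$,
\begin{equation}\label{eq:main}
\sup_{y\in Q,\ u\in\R^n}\Hm^k\bigl(\Phi(f^{-1}(y))\cap B(u,R)\bigr)
\geq\omega_kR^k.
\end{equation}
\end{theorem}

To see that this is sharp, let $P=[-1,1]^{d+1}$, let $\Phi$ be the inclusion,
and let $f$ be a coordinate projection onto $Q=[-1,1]^{d+1-k}$.
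A degree argument gives $\Rad_d(\Phi)\geq1$. Equality holds in
\eqref{eq:main} for every $R\leq1$, and \eqref{eq:main} fails for every $R>1$.

For maps that are merely continuous we lose a factor linear in $k$, but we can
use a much smaller measure of size. The \textbf{Hausdorff content}
$\HC_k(A)$ of a compact set $A$ is the infimum of $\sum_ir_i^k$ over finite
covers of $A$ by open balls of radii $r_i$.

\begin{theorem}\label{thm:content}
Let $P$ be a compact metrizable space, let $Q$ be a finite simplicial
complex, and let $f\colon P\to Q$ and $\Phi\colon P\to\R^n$ be continuous.
Suppose that $d\geq\max\{1,\dim Q\}$ and $\dim P\leq2d-1$.
Then there is $y\in Q$ with
\[
\HC_k\bigl(\Phi(f^{-1}(y))\bigr)\geq\frac{\Rad_d(\Phi)^k}{56k}.
\]
In particular, this one point $y$ satisfies
\begin{equation}\label{eq:covering}
\#\bigl(\Phi(f^{-1}(y)),r\bigr)\geq
\frac1{56k}\left(\frac{\Rad_d(\Phi)}r\right)^k
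\qquad\text{for all }r>0.
\end{equation}
\end{theorem}

The exponent $k$ is optimal. The factor $(56k)^{-1/k}$ by which the radius is
multiplied in the content bound tends to $1$ as $k\to\infty$. Linear
projections of a round ball show that it cannot exceed $1$.

For measure in place of content, the bound on $\dim P$ can be dropped.
Let $\mathcal S^k$ denote the spherical Hausdorff measure, which agrees with
$\Hm^k$ on rectifiable sets.

\begin{corollary}\label{cor:measure}
Let $P,Q,f,\Phi$ be as in Theorem \ref{thm:content}, but with $\dim P$
arbitrary, and let $d\geq\max\{2,\dim Q\}$. Then some $y\in Q$ satisfies
\[
\mathcal S^k\bigl(\Phi(f^{-1}(y))\bigr)\geq
\frac{\omega_k\Rad_d(\Phi)^k}{56k}.
\]
\end{corollary}

\begin{remark}
We do not know whether Theorem \ref{thm:volume} holds for surfaces, or whether
Theorem \ref{thm:content} holds without the bound on $\dim P$.
Both restrictions come from Proposition \ref{prop:HOST} below.
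Our balls and widths are measured in the ambient Euclidean space.
The order of $C(k)$ for the intrinsic distance of a Riemannian manifold is
not settled here.
\end{remark}

\subsection{General metric spaces and mean dimension}\label{subsec:general}

Every compact metric space $X$ satisfies
\begin{equation}\label{eq:LLNR}
\UW_{n-1}(X)\leq C_n\,\HC_n(X)^{1/n}.
\end{equation}
This is due to Liokumovich, Lishak, Nabutovsky and Rotman \cite{LLNR}, and
$C_n$ can be taken linear in $n$ \cite{Nabutovsky}.
Theorem \ref{thm:content} suggests that $C_n$ might be bounded.
That would give the order $\sqrt n$ in the inequality between width and total
volume for all closed Riemannian manifolds. We show that it is false.

\begin{theorem}\label{thm:counter}
For all large $n$ there is a compatible metric on $\R P^n$ such that
$\R P^n$ is covered by $e^{o(n)}$ open sets of diameter at most $2$, and
\[
\UW_{n-1}(\R P^n)\geq\frac{\log n}{5\log\log n}.
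\]
Hence the optimal constant in \eqref{eq:LLNR} is at least
$\log n/(11\log\log n)$ for large $n$.
\end{theorem}

The construction extends the phenomenon behind the triangulations of
$\R P^n$ with subexponentially many vertices, due to Adiprasito, Avvakumov
and Karasev \cite{AAK}.

There is a consequence for dynamics. For a homeomorphism $T$ of a compact
metric space $(X,\mathbf d)$, put
$\mathbf d_N(x,x')=\max_{0\leq j<N}\mathbf d(T^jx,T^jx')$.
Let $\widim_L(X,\mathbf d_N)$ be the least dimension of a finite complex to
which $X$ maps continuously with fibers of $\mathbf d_N$-diameter less than $L$.
Lindenstrauss and Weiss \cite{LW} bound the growth rate of $\widim_L$ by the
entropy at a sufficiently small scale. The next statement shows that no
universal ratio between the two scales is enough.

\begin{corollary}\label{cor:dynamics}
For all $L,\eta>0$ there is such a system $(X,T,\mathbf d)$ with
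\[
\lim_{N\to\infty}\frac{\log\#\bigl((X,\mathbf d_N),3\bigr)}N
<\eta\lim_{N\to\infty}\frac{\widim_L(X,\mathbf d_N)}N.
\]
\end{corollary}

\subsection{Organization of the paper}

In \S\ref{sec:props} we introduce barrier functions on hyperbolic space, state
three propositions about them, and deduce the results of
\S\ref{subsec:volume} and \S\ref{subsec:waist}.
The first proposition turns barriers into low-dimensional approximations and
is proved in \S\ref{sec:approx}. The other two construct barriers and are
proved in \S\ref{sec:barriers}.
The results of \S\ref{subsec:general} are proved in \S\ref{sec:counter},
which can be read independently.

\section{Three propositions and the proofs of the waist inequalities}
\label{sec:props}

\subsection{Main propositions}

Fix integers $1\leq k\leq n$. Let $S^{n+1}$ be the unit sphere in
$\R^n\times\R^2$, and let $\pi\colon S^{n+1}\to B^n$ be the projection to the
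first factor. Let
\[
\HH=\{z=(z_0,z')\in\R\times\R^{n+2}\mid z_0^2-|z'|^2=1,\ z_0>0\}
\]
be the hyperbolic space of dimension $n+2$, with metric $g$. We use polar
coordinates
\[
z(t,\xi)=(\cosh t,\ \xi\sinh t)\qquad(t\geq0,\ \xi\in S^{n+1})
\]
around the point $o=(1,0)$.

A smooth function $U\colon\HH\to[0,\infty)$ is \textbf{admissible} if $U$ and
$|\nabla U|$ are bounded and the trace of $\Hess U$ on every
$(k+2)$-dimensional tangent subspace is nonpositive.
Nonnegative linear combinations of admissible functions are admissible.
For a compact set $A\subset B^n$ and $\rho>0$, put
\[
A^\rho=\{z(\rho,\xi)\mid\pi(\xi)\in A\}.
\]
A \textbf{$\rho$-barrier} for $A$ is an admissible function $U$ with
\[
U(o)<1\qquad\text{and}\qquad U>1\ \text{ on }A^\rho.
\]
The zero function is a barrier for the empty set.

Given $f\colon P\to Q$, $\Phi\colon P\to\R^n$ and $R>0$, we rescale the part
of a fiber that lies in a ball:
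\[
A_{y,u}=\{x\in B^n\mid u+Rx\in\Phi(f^{-1}(y))\}
\qquad(y\in Q,\ u\in\R^n).
\]
The set of triples $(y,u,x)$ with $x\in A_{y,u}$ is compact. So $A_{y,u}$ is
empty for large $|u|$, and every neighborhood of $A_{y,u}$ contains
$A_{y',u'}$ for $(y',u')$ close to $(y,u)$.

\begin{proposition}[From barriers to approximation]\label{prop:approx}
Let $P,Q,f,\Phi,d$ satisfy the assumptions of Theorem \ref{thm:content}, and
let $d<n$ and $R>0$. Suppose that there is $\rho>0$ such that every set
$A_{y,u}$ has a $\rho$-barrier. Then $\Rad_d(\Phi)\leq R$.
\end{proposition}

\begin{proposition}[Barriers for small content]\label{prop:content}
Let $A\subset B^n$ be compact with $\HC_k(A)<1/(56k)$. Then $A$ has a compact
neighborhood in $B^n$ which has a $\rho$-barrier for all sufficiently large
$\rho$.
\end{proposition}

\begin{proposition}[Barriers for small volume]\label{prop:volume}
For every integer $J\geq1$ and every $0<\theta<1$ there is $\rho>0$ with the
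following property. If $A\subset B^n$ is a union of at most $J$ compact convex
sets and $\Hm^k(A)\leq\theta\omega_k$, then $A$ has a $\rho$-barrier.
\end{proposition}

The plan is that of \cite{HOST}: use Morse theory of a potential to move the
dual skeleton of a fine grid away from the fibers, and then convert this into
an approximation. There the obstacles are poles of a Riesz potential inside
the ambient space, which causes the loss in the exponent.
Here they are placed near the ideal boundary of $\HH$, where the Poisson kernel
has exactly the right exponent and total mass. An additional Euclidean
coordinate records the passage from $o$ to infinity.

Several ingredients are classical. The trace condition is
plurisuperharmonicity in the sense of Harvey and Lawson \cite{HL}.
Integrals of powers of the Poisson kernel appear in the work of Li and Yau
\cite{LY} and of Besson, Courtois and Gallot \cite{BCG}.
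Akopyan and Karasev \cite{AK} used the projection $\pi$ to pass from the waist
of the sphere to the waist of the ball.

\subsection{Proofs of the waist inequalities}

We may assume $d<n$ throughout, so that $k\leq n$. Let
\[
\Gamma=\{(f(p),\Phi(p))\mid p\in P\}\subset Q\times\R^n.
\]
Replacing $(P,f,\Phi)$ by $\Gamma$ with its two projections does not change
the sets $\Phi(f^{-1}(y))$ and does not decrease $\Rad_d$.
If all these sets have topological dimension at most $k$ and $d\geq2$, then
the classical Hurewicz theorem \cite[Theorem VI.7]{HW} gives
\begin{equation}\label{eq:Gamma}
\dim\Gamma\leq\dim Q+k=d+1\leq2d-1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that \eqref{eq:main} fails. Then there is $0<\theta<1$ with
$\Hm^k(A_{y,u})\leq\theta\omega_k$ for all $y$ and $u$.
Each fiber of $f$ meets each simplex in a convex set. So $\Phi(f^{-1}(y))$ and
$A_{y,u}$ are unions of at most $J$ compact convex sets, where $J$ is the
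number of simplices of $P$. These convex sets have finite $\Hm^k$-measure,
hence dimension at most $k$, and \eqref{eq:Gamma} holds.
By Proposition \ref{prop:volume}, all the sets $A_{y,u}$ have $\rho$-barriers
for one value of $\rho$. Proposition \ref{prop:approx}, applied to $\Gamma$,
gives $\Rad_d(\Phi)\leq R$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
The function $u\mapsto\Vol(M\cap B(u,R))$ is upper semicontinuous and has
compact support. So its maximum is less than $\omega_k(R')^k$ for some $R'<R$.
Triangulate $M$ smoothly. There are maps $\Phi_j\colon M\to\R^n$, affine on the
simplices of suitable subdivisions, which converge to the inclusion uniformly
together with their first derivatives \cite[\S9]{Munkres}.
As $j\to\infty$ we have, uniformly in $u$,
\[
\Hm^k(\Phi_j(M)\cap B(u,R'))\leq(1+o(1))\Vol(M\cap B(u,R)).
\]
Theorem \ref{thm:main}, with $Q$ a point and $d=k-1$, now gives
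$\Rad_{k-1}(\Phi_j)\leq R'$ for large $j$. Since $\Rad_d$ is continuous under
uniform convergence, $\Rad_{k-1}(M)\leq R'<R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:content}]
The function $y\mapsto\HC_k(\Phi(f^{-1}(y)))$ is upper semicontinuous, so it
attains its maximum. If the theorem fails, this maximum is less than
$R^k/(56k)$ for some $0<R<\Rad_d(\Phi)$.
Then $\HC_k(A_{y,u})<1/(56k)$ for all $y$ and $u$.
By Proposition \ref{prop:content}, each $(y,u)$ has a neighborhood on which all
the sets $A_{y',u'}$ have $\rho$-barriers, for every $\rho$ above some
threshold. Finitely many of these neighborhoods cover the compact set where
$A_{y,u}\neq\emptyset$. So one value of $\rho$ works for all $(y,u)$.
Proposition \ref{prop:approx} gives the contradiction $\Rad_d(\Phi)\leq R$.

A set of diameter less than $r$ lies in an open ball of radius $r$, and
\eqref{eq:covering} follows.
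\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:measure}]
We may assume that every $\Phi(f^{-1}(y))$ has finite $\mathcal S^k$-measure.
Then it has topological dimension at most $k$ \cite[Chapter VII]{HW}, so
\eqref{eq:Gamma} holds. Apply Theorem \ref{thm:content} to $\Gamma$ and use
$\omega_k\HC_k\leq\mathcal S^k$.
\end{proof}

\section{Proof of Proposition \ref{prop:approx}}\label{sec:approx}

\subsection{Morse theory on hyperbolic space}

For a linear function $\ell(z)=az_0-\langle b,z'\rangle$ restricted to $\HH$,
we have the standard identities
\begin{equation}\label{eq:linear}
\Hess\ell=\ell\,g,\qquad|\nabla\ell|^2=\ell^2+|b|^2-a^2.
\end{equation}

\begin{lemma}\label{lem:Morse}
Let $U$ be admissible, let $\varepsilon>0$, and put $H=U-\varepsilon z_0$.
Then for every $c\in\R$ the set $\{H<c\}$ is nonempty and $(n-k)$-connected.
\end{lemma}

\begin{proof}
By \eqref{eq:linear}, the trace of $\Hess H$ on every $(k+2)$-dimensional
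subspace is strictly negative. So at each point $\Hess H$ has at most $k+1$
nonnegative eigenvalues, and hence at least $n-k+1$ negative ones.
Since $U$ and $|\nabla U|$ are bounded and $z_0=\cosh t$, the function $H$
tends to $-\infty$ at infinity, and $\partial H/\partial t<0$ for $t\geq t_0$
if $t_0$ is large.

Let $C\subset\{H<c\}$ be compact. Perturb $H$ inside $\{t<t_0+1\}$ to a Morse
function $\widetilde H$. If the perturbation is small in the $C^2$ norm, then
all critical points of $\widetilde H$ have index at least $n-k+1$, and there
is a regular value $a$ with
\[
C\subset\{\widetilde H\leq a\}\subset\{H<c\}.
\]
Take $b<a$ smaller than the minimum of $\widetilde H$ on $\{t\leq t_0+1\}$.
Each ray from $o$ meets $\{\widetilde H=b\}$ once and transversally. Hence
$\{\widetilde H\leq b\}$ is homeomorphic to $S^{n+1}\times[0,\infty)$, which is
$n$-connected. The set $\widetilde H^{-1}([b,a])$ is compact. By
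\cite[\S3]{Milnor}, the set $\{\widetilde H\leq a\}$ is obtained up to homotopy
from $\{\widetilde H\leq b\}$ by attaching cells of dimension at least
$n-k+1$. It is therefore $(n-k)$-connected.

Thus every compact subset of $\{H<c\}$ lies in an $(n-k)$-connected subset
of $\{H<c\}$, which proves the lemma.
\end{proof}

\subsection{Construction of the approximation}

For $h>0$, let $L(N,d,h)\subset\R^N$ be the $(N-d-1)$-skeleton of the cubical
grid with vertex set $h(\mathbb Z+\frac12)^N$.
We use the following result, restated for the Euclidean norm.

\begin{proposition}[{\cite[Proposition 3.2]{HOST}}]\label{prop:HOST}
Let $1\leq d<N$ and $h,R>0$, and let $P$ be a finite simplicial complex with
$\dim P\leq2d-1$. Let $\Phi\colon P\to\R^N$ and
$F\colon P\times L(N,d,h)\to\R^N$ be continuous, with
\[
|F(p,v)-v|\leq R,\qquad F(p,v)\neq\Phi(p)
\]
for all $p$ and $v$. Then there is a continuous map $\varphi$ from $P$ to the
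$d$-skeleton of the cubical grid with vertex set $h\mathbb Z^N$ such that
$|\varphi-\Phi|<R+4h\sqrt N$ on $P$.
\end{proposition}

We apply it in $\R^{n+1}$, although $\Phi$ takes values in $\R^n$.

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Fix $h>0$ and put $L=L(n+1,d,h)$, so that $\dim L=n-d$. Write points of
$\R^{n+1}$ as $(u,w)\in\R^n\times\R$.
Choose $M\in h(\mathbb Z+\frac12)$ so large that $A_{y,u}=\emptyset$ for
$u\notin[-M,M]^n$. Put
\[
K=Q\times\Bigl(L\cap\bigl([-M,M]^n\times[-\tfrac h2,\tfrac h2]\bigr)\Bigr),
\qquad K_\pm=K\cap\{w=\pm\tfrac h2\}.
\]
We triangulate $K$ so that $K_-$ and $K_+$ are subcomplexes. Note that
\begin{equation}\label{eq:dimK}
\dim K\leq\dim Q+n-d=n-k+1.
\end{equation}
For $x=(y,u,w)\in K$ we write $A_x=A_{y,u}$.

\step{Step 1: A continuous family of barriers.}
A $\rho$-barrier for $A_x$ is also a $\rho$-barrier for $A_{x'}$ when $x'$ is
close to $x$. So there are finitely many admissible functions $U_i$ and a
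partition of unity $(\lambda_i)$ on $K$ such that $U_i$ is a $\rho$-barrier
for $A_x$ whenever $\lambda_i(x)>0$. Choose $\gamma>0$ with
$U_i(o)\leq1-2\gamma$ for all $i$, and define
\[
H_x(z)=\sum_i\lambda_i(x)U_i(z)-\frac{\gamma}{\cosh\rho}\,z_0.
\]
Then
\begin{equation}\label{eq:levels}
H_x(o)\leq1-2\gamma,\qquad H_x>1-\gamma\ \text{ on }A_x^\rho.
\end{equation}
Fix a point $z_\infty$ at distance at least $2\rho$ from $o$ such that
$H_x(z_\infty)\leq1-2\gamma$ for all $x\in K$.

\step{Step 2: A section joining $o$ to $z_\infty$.}
We construct a continuous map $\zeta\colon K\to\HH$ with
\begin{equation}\label{eq:section}
\zeta=o\ \text{ on }K_-,\qquad\zeta=z_\infty\ \text{ on }K_+,\qquad
\zeta(x)\notin A_x^\rho\ \text{ for all }x\in K.
\end{equation}
The induction is the one used in \cite[\S4.2]{HOST}.
Put $\eta=\gamma/(2\dim K+1)$. Since the $U_i$ are bounded, we can subdivide
$K$ so that $\sup_\HH|H_x-H_{x'}|<\eta$ whenever $x$ and $x'$ lie in one
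simplex. Define $\zeta$ on $K_\pm$ as required, and put $\zeta=o$ at the other
vertices. We extend it over the skeleta so that
\begin{equation}\label{eq:skeleton}
H_x(\zeta(x))<1-2\gamma+(2j+1)\eta\qquad\text{on the $j$-skeleton}.
\end{equation}
This bound holds at the vertices and on $K_\pm$.

Let $\sigma$ be a $j$-simplex not contained in $K_-\cup K_+$, where $j\geq1$,
and pick $x_\sigma\in\sigma$. By induction, $\zeta$ maps $\partial\sigma$ into
$\{H_{x_\sigma}<1-2\gamma+2j\eta\}$. This set is $(j-1)$-connected by
Lemma \ref{lem:Morse} and \eqref{eq:dimK}. So $\zeta$ extends to a map from
$\sigma$ into it, and the extension satisfies \eqref{eq:skeleton}.
In the end $H_x(\zeta(x))<1-\gamma$ on $K$. Together with \eqref{eq:levels},
this gives \eqref{eq:section}.

Since $\HH$ is homeomorphic to $\R^{n+2}$, the Tietze theorem extends $\zeta$
to $Q\times(L\cap\{|w|\leq h/2\})$, with value $o$ for $w=-h/2$ and value
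$z_\infty$ for $w=h/2$. We still have $\zeta(y,u,w)\notin A_{y,u}^\rho$,
because this set is empty at the new points.

\step{Step 3: Moving the dual skeleton.}
For $z=z(t,\xi)$ put
\[
\tau(z)=\min\{1,\ t/\rho-1\}\in[-1,1],\qquad
\beta(z)=(1-|\tau(z)|)\,\pi(\xi)\in B^n.
\]
Both maps are continuous on $\HH$. We have $(\beta,\tau)=(0,-1)$ at $o$ and
$(\beta,\tau)=(0,1)$ at $z_\infty$. Hence the formula
\[
G(y,u,w)=
\begin{cases}
\bigl(u+R\,\beta(\zeta(y,u,w)),\ \frac h2\,\tau(\zeta(y,u,w))\bigr)&(|w|\leq h/2),\\
(u,w)&(|w|\geq h/2)
\end{cases}
\]
defines a continuous map $G\colon Q\times L\to\R^{n+1}$. It satisfies
$|G(y,v)-v|\leq R+h$.

We claim that
\begin{equation}\label{eq:avoid}
G(y,v)\notin\Phi(f^{-1}(y))\times\{0\}\qquad(y\in Q,\ v\in L).
\end{equation}
If the last coordinate of $G(y,u,w)$ vanishes, then $|w|\leq h/2$ and
$\zeta(y,u,w)=z(\rho,\xi)$ for some $\xi$. The first coordinate is then
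$u+R\pi(\xi)$. Step 2 gives $\pi(\xi)\notin A_{y,u}$, which is the claim.

\step{Step 4: Passing to a polyhedron.}
The set
\[
Z=\{(y,a)\in Q\times\R^n\mid(a,0)=G(y,v)\text{ for some }v\in L\}
\]
is closed, because $|G(y,v)-v|$ is bounded. By \eqref{eq:avoid} it is disjoint
from the compact set $\Gamma=(f,\Phi)(P)$.

Embed $Q$ in a Euclidean space as a neighborhood retract. Take a fine finite
open cover of $P$ whose nerve $P'$ has dimension at most $2d-1$, and let
$\alpha\colon P\to P'$ be given by a partition of unity. Send each vertex of
$P'$ to the value of $(f,\Phi)$ at a point of the corresponding open set,
extend affinely, and retract the first component to $Q$.
If the cover is fine enough, this gives continuous maps $f'\colon P'\to Q$ and
$\Phi'\colon P'\to\R^n$ such that $(f',\Phi')(P')$ is disjoint from $Z$ and
$|\Phi'\circ\alpha-\Phi|<h$.

Apply Proposition \ref{prop:HOST} to $(\Phi',0)\colon P'\to\R^{n+1}$ and
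$F(p,v)=G(f'(p),v)$. The resulting map $\varphi$ has compact image, which lies
in a finite complex of dimension at most $d$. Composing with $\alpha$ and with
the projection to $\R^n$, we obtain
\[
\Rad_d(\Phi)\leq R+2h+4h\sqrt{n+1}.
\]
Since $h>0$ is arbitrary, the proposition follows.
\end{proof}

\section{Proofs of Propositions \ref{prop:content} and \ref{prop:volume}}
\label{sec:barriers}

In this section we put $m=k+1$. Admissibility is then a condition on traces
over $(m+1)$-dimensional subspaces.

\subsection{Barriers for small content}

\begin{lemma}\label{lem:cap}
For $0<\sigma<\sigma'<1$ there is $\rho_0>0$ with the following property.
For every closed ball $B\subset\R^{n+2}$ of radius $\sigma$ there is an
admissible function $U$ with $U(o)\leq(\sigma')^m$ and
\[
U(z(\rho,\xi))>1\qquad(\xi\in B\cap S^{n+1},\ \rho\geq\rho_0).
\]
\end{lemma}

\begin{proof}
The set $B\cap S^{n+1}$, if nonempty, is a spherical cap of diameter at most
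$2\sigma<2$. So it lies in
$\{\xi\mid\langle\xi,v\rangle\geq\sqrt{1-\sigma^2}\}$ for some unit vector $v$.
Choose $0<\vartheta<\pi/2$ with $\sigma<\sin\vartheta<\sigma'$, and put
\[
\ell(z)=\frac{z_0\cos\vartheta-\langle v,z'\rangle}{\sin\vartheta},\qquad
W=\bigl(1+\max\{\ell,0\}^2\bigr)^{-m/2}.
\]
By \eqref{eq:linear}, $\Hess\ell=\ell g$ and $|\nabla\ell|^2=1+\ell^2$.
Consider a point where $\ell>0$ and an $(m+1)$-dimensional tangent subspace
$E$. The projection of $\nabla\ell$ to $E$ has squared length $q(1+\ell^2)$
with $0\leq q\leq1$. The chain rule gives
\[
\operatorname{tr}_E\Hess W
=-m(1+\ell^2)^{-m/2-1}\bigl(q+(1-q)(m+1)\ell^2\bigr)\leq0.
\]
Moreover $|\nabla W|\leq m$ there, and $W(o)=\sin^m\vartheta$.

Put $a=(\sigma'/\sin\vartheta)^m>1$. Choose a smooth, concave, nondecreasing
function $\chi$ on $[0,1]$ with $0\leq\chi(t)\leq at$, which equals a constant
greater than $1$ near $t=1$. Then $U=\chi\circ W$ is constant near
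$\{\ell\leq0\}$, so it is smooth. On $\{\ell>0\}$ we have
\[
\Hess U=\chi'(W)\Hess W+\chi''(W)\,dW\otimes dW.
\]
Hence $U$ is admissible, and $U(o)\leq(\sigma')^m$.
Finally, $\ell(z(\rho,\xi))\leq0$ for all $\xi\in B\cap S^{n+1}$ as soon as
$\sqrt{1-\sigma^2}\,\tanh\rho\geq\cos\vartheta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:content}]
Cover $A$ by the interiors of finitely many balls $B(p_i,r_i)$ with
$56k\sum_ir_i^k<1$. Then $A'=B^n\cap\bigcup_iB(p_i,r_i)$ is a compact
neighborhood of $A$ in $B^n$.

Consider one of these balls $B(p,r)$, and note that $r<1$.
If $(x,w)\in S^{n+1}$ and $x\in B(p,r)$, then $|x|$ lies in a fixed subinterval
of $[0,1]$ of length at most $2r$. So $|w|^2=1-|x|^2$ lies in a fixed interval
$I\subset[0,1]$ of length at most $4r$. Put $\delta=r/\sqrt k$, and take a
maximal $\delta$-separated set $\{w_j\}$ in $\{w\in\R^2\mid|w|^2\in I\}$.
The open discs of radius $\delta/2$ around the $w_j$ are disjoint. On their
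union, $|w|^2$ stays in an interval of length at most
$4r+2(\delta+\delta^2/4)\leq7r$. Comparing areas, there are at most
$28r/\delta^2=28k/r$ points $w_j$.

The balls in $\R^{n+2}$ with centers $(p,w_j)$ and radius
$\sigma=r\sqrt{1+1/k}$ cover $\pi^{-1}(B(p,r)\cap B^n)$. Since
$(1+1/k)^{k+1}\leq4$, we have $\sigma^m\leq2r^{k+1}$. So the $m$-th powers of
their radii sum to at most $56kr^k$.

It follows that $\pi^{-1}(A')$ is covered by finitely many closed balls whose
radii satisfy $\sum_j\sigma_j^m<1$. Choose $\sigma_j'>\sigma_j$ with
$\sum_j(\sigma_j')^m<1$. The sum of the functions given by
Lemma \ref{lem:cap} is a $\rho$-barrier for $A'$ for all large $\rho$.
\end{proof}

\subsection{Barriers for small volume}

Let $|S^m|$ be the volume of the unit $m$-sphere. For $\nu\in S^{n+1}$ put
$\ell_\nu(z)=z_0-\langle\nu,z'\rangle>0$.

\begin{lemma}\label{lem:Poisson}
Let $\Sigma\subset S^{n+1}$ be a round $m$-dimensional sphere of radius $a$,
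and let $D\subset\Sigma$ be a Borel set. Then
\[
U_D(z)=\frac1{|S^m|}\int_D\ell_\nu(z)^{-m}\,d\Hm^m(\nu)
\]
is admissible, and $U_D(o)=\Hm^m(D)/|S^m|$.
Moreover, for all $a_0,\delta,\eta>0$ there is $\rho_0$, independent of
$\Sigma$ and $D$, such that
\[
U_D(z(\rho,\xi))>\frac1{1+\eta}
\]
whenever $\rho\geq\rho_0$, $a\geq a_0$, $\xi\in\Sigma$ and
$\Sigma\cap B(\xi,\delta)\subset D$.
\end{lemma}

\begin{proof}
By \eqref{eq:linear}, $\Hess\ell_\nu=\ell_\nu g$ and $|\nabla\ell_\nu|=\ell_\nu$.
So the trace of $\Hess(\ell_\nu^{-m})$ on an $(m+1)$-dimensional subspace is
\[
m(m+1)(q-1)\,\ell_\nu^{-m}\leq0,
\]
where $q\ell_\nu^2$ is the squared length of the projection of
$\nabla\ell_\nu$ to that subspace.
For fixed $z$, the function $\nu\mapsto\ell_\nu(z)^{-1}$ is the conformal factor
of the M\"obius transformation of $S^{n+1}$ induced by an isometry taking $z$
to $o$. This transformation maps $\Sigma$ to a round $m$-sphere of radius at
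most $1$. Hence $U_D\leq1$. Also $|\nabla U_D|\leq mU_D$. So $U_D$ is
admissible. The value at $o$ follows from $\ell_\nu(o)=1$.

For the last assertion, put $v=e^\rho(\nu-\xi)/2$. Then
\[
\ell_\nu(z(\rho,\xi))=e^{-\rho}+\frac{\sinh\rho}2|\nu-\xi|^2
\leq e^{-\rho}(1+|v|^2).
\]
Consequently
\[
U_D(z(\rho,\xi))\geq\frac1{|S^m|}\int_{\Sigma'}
\left(\frac2{1+|v|^2}\right)^m d\Hm^m(v).
\]
Here $\Sigma'$ is the part inside $B(0,\delta e^\rho/2)$ of an $m$-sphere
through $0$ of radius at least $a_0e^\rho/2$. Up to a rotation, $\Sigma'$
converges to $\R^m$ smoothly on compact sets as $\rho\to\infty$, uniformly in
$a\geq a_0$. By stereographic projection, the integral over $\R^m$ equals
$|S^m|$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:volume}]
Choose $\eta>0$ with $(1+\eta)(\theta+\eta)+\eta<1$.

\step{Step 1: Enlarging the flat pieces.}
Each of the convex sets forming $A$ has dimension at most $k$. Assign to it an
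affine $k$-plane containing it. For each plane $E$ that occurs, let $A_E$ be
the union of the sets assigned to $E$, and let $A_E^+$ be the closed
$\delta$-neighborhood of $A_E$ in $E$.
Distinct $k$-planes meet in null sets, so $\sum_E\Hm^k(A_E)=\Hm^k(A)$.
By Steiner's formula, passing to the $\delta$-neighborhood increases the volume
of a convex subset of $\R^k$ of diameter at most $2$ by $O_k(\delta)$.
So we can fix $\delta>0$, depending only on $J$, $k$ and $\eta$, such that
\begin{equation}\label{eq:enlarge}
\sum_E\Hm^k(A_E^+)\leq(\theta+\eta)\omega_k.
\end{equation}

\step{Step 2: Lifting to the sphere.}
The set $\Sigma_E=\pi^{-1}(E\cap B^n)$ is a round $m$-sphere of radius
$a_E\leq1$, or a point if $a_E=0$. By Archimedes' theorem, the projection
sends the volume measure of $\Sigma_E$ to $2\pi a_E$ times the Lebesgue
measure on $E\cap B^n$. In particular $|S^m|=2\pi\omega_k$.
Hence $D_E=\pi^{-1}(A_E^+\cap B^n)$ satisfies
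\begin{equation}\label{eq:Archimedes}
\frac{\Hm^m(D_E)}{|S^m|}\leq\frac{\Hm^k(A_E^+)}{\omega_k}.
\end{equation}
If $\pi(\xi)\in A_E$, then $D_E$ contains $\Sigma_E\cap B(\xi,\delta)$, because
the projection is $1$-Lipschitz.

\step{Step 3: The barrier.}
Fix $0<a_0<1/2$ with $J(2a_0)^m\leq\eta$. If $a_E<a_0$, then $\Sigma_E$ lies
in a ball of radius $a_0$. In that case let $V_E$ be the function given by
Lemma \ref{lem:cap} with $\sigma=a_0$ and $\sigma'=2a_0$. Put
\[
U=(1+\eta)\sum_{a_E\geq a_0}U_{D_E}+\sum_{a_E<a_0}V_E.
\]
This function is admissible. By \eqref{eq:enlarge} and \eqref{eq:Archimedes},
\[
U(o)\leq(1+\eta)(\theta+\eta)+\eta<1.
\]
Let $\rho$ exceed the thresholds in Lemmas \ref{lem:cap} and
\ref{lem:Poisson}. These do not depend on $A$. If $\pi(\xi)\in A_E$, then the
term of $U$ belonging to $E$ exceeds $1$ at $z(\rho,\xi)$, and the other terms
are nonnegative. So $U$ is a $\rho$-barrier for $A$.
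\end{proof}

\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}

\subsection{Small covers that keep antipodal points apart}

Let $\mathcal U$ be a cover of a space. We say that $x$ and $x'$ are
\textbf{joined by an $s$-chain} if there are points $x=x^0,x^1,\dots,x^s=x'$
such that each pair $x^{j-1},x^j$ lies in a member of $\mathcal U$.
Repetitions are allowed. A cover of a sphere is \textbf{symmetric} if it is
invariant under $U\mapsto-U$.

\begin{proposition}\label{prop:cover}
Let $r\geq2$ and $s\geq1$ be integers with $n+1\leq r^s$. Then $S^n$ has a
symmetric open cover $\mathcal U$ with
\begin{equation}\label{eq:count}
\log|\mathcal U|\leq r^{s-1}\bigl(2\log r+s\log(8s+1)\bigr)
\end{equation}
such that no two antipodal points are joined by an $s$-chain.
\end{proposition}

For fixed $s$ this gives $\exp(O(n^{1-1/s}\log n))$ sets. For $s=2$, such a
cover is also provided by the open stars of the triangulation in \cite{AAK}.
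In our cover, each member prescribes approximate values for a small fraction of
the coordinates. These coordinates are chosen so that the members along any
$s$-chain all prescribe one common coordinate, which is far from zero.

\begin{proof}
By restricting to a subsphere we may assume $n+1=r^s$. Index the coordinates of
$\R^{n+1}$ by the leaves of the rooted $r$-ary tree of depth $s$, and identify
$S^n$ with $\{x\mid\max_t|x_t|=1\}$. For a vertex $v$ of the tree, let $x(v)$
be the maximum of $|x_t|$ over the leaves $t$ below or equal to $v$.

\step{Step 1: The cover.}
A \emph{rule} $\sigma$ chooses a child $\sigma(v)$ of each internal vertex $v$.
Let $\sigma^*(v)$ be the leaf reached from $v$ by following $\sigma$.
Let $\Lambda(\sigma)$ be the set of leaves whose path from the root contains at
least one edge of the form $(v,\sigma(v))$. Then
$\sigma^*(v)\in\Lambda(\sigma)$ for every internal vertex $v$, and
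$|\Lambda(\sigma)|\leq sr^{s-1}$.

Put $\delta=1/(4s)$. For a rule $\sigma$ and a function
$a\colon\Lambda(\sigma)\to\delta\mathbb Z\cap[-1,1]$, let $U_{\sigma,a}$ be the
open set of all $x\in S^n$ such that
\[
|x_t-a_t|<\delta\quad(t\in\Lambda(\sigma)),\qquad
|x_{\sigma^*(v)}|>x(v)-\delta\quad(v\text{ internal}).
\]
Every $x$ lies in such a set: let $\sigma(v)$ be a child of $v$ at which
$x(\cdot)$ is largest, and round the coordinates of $x$.
Also $-U_{\sigma,a}=U_{\sigma,-a}$. There are at most $2r^{s-1}$ internal
vertices and $8s+1$ choices for each $a_t$, which gives \eqref{eq:count}.

\step{Step 2: Chains.}
If $x,x'\in U_{\sigma,a}$ and $v$ is internal, then
\begin{equation}\label{eq:descent}
x'(\sigma(v))\geq|x'_{\sigma^*(v)}|>|x_{\sigma^*(v)}|-2\delta>x(v)-3\delta.
\end{equation}
Consider an $s$-chain with $x^{j-1},x^j\in U_{\sigma_j,a_j}$. Let $v_0$ be the
root and put $v_j=\sigma_j(v_{j-1})$. The leaf $t=v_s$ belongs to
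$\Lambda(\sigma_j)$ for every $j$. Hence
\[
|x^s_t-x^0_t|<2s\delta=\tfrac12.
\]
On the other hand $x^0(v_0)=1$, and \eqref{eq:descent} gives
$x^j(v_j)>x^{j-1}(v_{j-1})-3\delta$. Hence
\[
|x^s_t|>1-3s\delta=\tfrac14.
\]
These two inequalities exclude $x^s=-x^0$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:counter} and
Corollary \ref{cor:dynamics}}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $n$ be large, and put
\[
s=\left\lfloor\frac{\log n}{2\log\log n}\right\rfloor,\qquad
r=\bigl\lceil(n+1)^{1/s}\bigr\rceil,\qquad L_n=\frac{s-2}2.
\]
Then $(n+1)^{1/s}\geq(\log n)^2\geq s$, so $r^s\leq e(n+1)$.
Let $\mathcal U$ be the cover from Proposition \ref{prop:cover}, with empty sets
discarded. By \eqref{eq:count},
\[
\log|\mathcal U|\leq e(n+1)\,\frac{2\log r+s\log(8s+1)}r=o(n).
\]

\step{Step 1: The metric.}
Join two members of $\mathcal U$ by an edge if they intersect. Let $D$ be the
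minimum of $s$ and the distance in this graph. Then $D(U,-U)=s$ for every $U$,
since a path with at most $s-1$ edges from $U$ to $-U$ would give an $s$-chain
between antipodal points.
Take a partition of unity $(\lambda_W)$ subordinate to $\mathcal U$ with
$\lambda_{-W}(-x)=\lambda_W(x)$, and put
\[
\Psi_V(x)=\sum_{W\in\mathcal U}\lambda_W(x)D(V,W)\qquad(V\in\mathcal U).
\]
If $x\in U$, then $|\Psi_V(x)-D(V,U)|\leq1$ for every $V$. Define
\[
\mathbf d_S(x,x')=\max\Bigl\{\max_t|x_t-x'_t|,\
\max_{V\in\mathcal U}|\Psi_V(x)-\Psi_V(x')|\Bigr\}.
\]
This is a compatible metric on $S^n$ for which the antipodal map is an isometry.
Each member of $\mathcal U$ has diameter at most $2$. Taking $V=U\ni x$ shows that
\begin{equation}\label{eq:antipodal}
\mathbf d_S(x,-x)\geq s-2=2L_n.
\end{equation}
Give $\R P^n$ the quotient metric $\mathbf d_{P}$. The images of the members
of $\mathcal U$ form an open cover by sets of diameter at most $2$. Thus
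$\HC_n(\R P^n)^{1/n}\leq2+o(1)$.

\step{Step 2: The width.}
We prove the following statement for every $N\geq1$. If $(\R P^n)^N$ carries the
maximum metric, then
\begin{equation}\label{eq:widim}
\widim_{L_n}\bigl((\R P^n)^N\bigr)\geq nN.
\end{equation}
Let $w_1,\dots,w_N\in H^1((\R P^n)^N;\mathbb Z/2)$ be the classes of the double
covers of the factors. By \eqref{eq:antipodal}, the double cover of $\R P^n$ is
trivial over each open ball of radius $L_n$. So all $w_i$ vanish on each open
set of diameter less than $L_n$.

Suppose that there is a map to a complex of dimension less than $nN$ with
fibers of diameter less than $L_n$. After repeated barycentric subdivision,
the preimages of the open stars have diameter less than $L_n$. The vertices of
a barycentric subdivision can be colored with $nN$ colors so that open stars of
one color are disjoint. Hence $(\R P^n)^N$ is covered by $nN$ open sets, on each
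of which all $w_i$ vanish. Then any product of $nN$ of these classes is zero.
This contradicts $w_1^n\cdots w_N^n\neq0$, and proves \eqref{eq:widim}.

For $N=1$ we obtain $\UW_{n-1}(\R P^n)\geq L_n\geq\log n/(5\log\log n)$.
Together with Step 1, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dynamics}]
Take $n$ so large that $L_n\geq L$ and $\log|\mathcal U|<\eta n$.
Let $T$ be the shift on $X=(\R P^n)^{\mathbb Z}$, with the metric
\[
\mathbf d(x,x')=\max\Bigl\{\mathbf d_P(x_0,x'_0),\
\sup_{j\in\mathbb Z}2^{-|j|}\min\{1,\mathbf d_P(x_j,x'_j)\}\Bigr\}.
\]
Prescribing the image of a member of $\mathcal U$ at each coordinate
$0,\dots,N-1$ gives an open cover of $X$ by at most $|\mathcal U|^N$ sets of
$\mathbf d_N$-diameter at most $2$. So the left-hand side of the required
inequality is less than $\eta n$.
Fixing the other coordinates gives an embedding of $(\R P^n)^N$ in
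$(X,\mathbf d_N)$ that does not decrease distances. By \eqref{eq:widim},
$\widim_L(X,\mathbf d_N)\geq nN$. So the right-hand side is at least $\eta n$.
\end{proof}

\end{document}
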